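\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\st}{st}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Planar and Euclidean Survivable Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\emph{Survivable network design} asks for a shortest network that joins each given pair of terminals by a prescribed number of edge-disjoint paths, where an edge may be bought several times. For every fixed bound $k$ on the requirements, we give polynomial-time approximation schemes (PTASs) on planar graphs, in Euclidean spaces of fixed dimension, and on graphs of bounded treewidth. Earlier schemes needed either $k=1$, which is Steiner forest, or requirements of the form $\min(r_u,r_v)$; on planar graphs the latter were limited to $k\le 3$. First, we extend the locality property of Bateni and Hajiaghayi from connected components to classes of higher connectivity. Next, we show that a light graph preserving Steiner trees also preserves survivable networks. Finally, for Euclidean instances with polynomially large requirements, we obtain a quasi-polynomial-time scheme.
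\end{abstract}

\section{Introduction}

Survivable network design is the standard model for building a communication network that tolerates link failures. Each pair of terminals states how many edge-disjoint paths it needs, and the goal is the cheapest network that provides them. On general graphs the problem is APX-hard, and Jain~\cite{Jain} gave a $2$-approximation algorithm. When all requirements are one, it is the \emph{Steiner forest} problem~\cite{AKR}, for which the factor $2$ was beaten only recently~\cite{AGHJM}.

Steiner forest is well understood on structured inputs. Borradaile, Klein and Mathieu~\cite{BKMforest} gave a PTAS in the Euclidean plane, and Bateni and Hajiaghayi~\cite{BH} based its analysis on a single \emph{locality property}. Bateni, Hajiaghayi and Marx~\cite{BHM} gave PTASs for planar graphs and graphs of bounded treewidth, and Chan, Hu and Jiang~\cite{CHJ} gave one for doubling metrics.

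Much less is known for higher connectivity. The existing schemes give each vertex a number $r_v$ and ask for $\min(r_u,r_v)$ paths between $u$ and $v$. In Euclidean space, Czumaj, Lingas and Zhao~\cite{CLZ} handle $r_v\le 2$, and any constant bound for edge-connectivity when parallel edges are allowed. On planar graphs, again with parallel copies allowed, Borradaile and Klein~\cite{BK} extended the Steiner tree scheme of~\cite{BKMtree} to $r_v\le2$. Borradaile and Zheng~\cite{BZ} reached $r_v\le 3$ using properties of triconnected planar graphs. Requirements of this form do not include Steiner forest, because they tell us in advance which terminals end up connected.

Two questions remain from this work: whether the planar schemes go beyond connectivity three, and whether arbitrary pairs can be combined with any connectivity above one. As far as we know, Jain's factor $2$ was the best general guarantee in both cases. We answer both questions positively.

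\subsection{Problem definition}

In the \emph{survivable network design problem} (SNDP) we are given a graph $G$ with non-negative edge lengths and a set of \emph{demands} $(s,s',r)$, where $r\in\{1,\dots,k\}$. The vertices $s$ and $s'$ are \emph{terminals}, and each is the \emph{mate} of the other. A \emph{network} is a multiset $H$ of edges, and $\len(H)$ counts every copy. It is \emph{feasible} if it contains $r$ edge-disjoint $s$--$s'$ paths for every demand. We write $\OPT$ for the minimum length of a feasible network. This is the model with repeated edges used in~\cite{AKR,BK,BZ}.

In \emph{Euclidean} SNDP the terminals are points of $\mathbb R^d$. The network may use any points as additional vertices, and its edges are segments.

\subsection{Our contribution}

All our algorithms are deterministic. The basic one is for bounded treewidth, where the problem is NP-hard already for $k=1$ and treewidth three~\cite{Gassner,BHM}.

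\begin{theorem}\label{thm:tw}
For all fixed $k$ and $w$, SNDP has a PTAS on graphs of treewidth at most $w$.
\end{theorem}

Its proof rests on a structural theorem (Section~\ref{sec:struct}) and a dynamic program (Section~\ref{sec:algo}). In Section~\ref{sec:reduce} we derive our two main results from it.

\begin{theorem}\label{thm:planar}
For every fixed $k$, SNDP has a PTAS on planar graphs.
\end{theorem}

\begin{theorem}\label{thm:euclid}
For all fixed $k$ and $d$, Euclidean SNDP in $\mathbb R^d$ has a PTAS. The same holds if the network must be a simple graph and the paths must be internally vertex-disjoint (edges may cross without forming a vertex).
\end{theorem}

The exponent of the running time depends on $k$. We do not obtain a PTAS when $k$ is part of the input, but in Section~\ref{sec:large} we prove the following.

\begin{theorem}\label{thm:qptas}
For fixed $d$, Euclidean SNDP with $n$ terminals and arbitrary requirements up to $k$ can be approximated within $1+\eps$ in time $2^{(\log(nk)/\eps)^{O(1)}}$.
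\end{theorem}

\subsection{Our techniques}

A subproblem of a dynamic program may contain many terminals whose mates lie outside it, and we cannot record how each of them is connected. The idea we take from Bateni and Hajiaghayi~\cite{BH}, who build on~\cite{BKMforest}, is to buy a little extra connectivity. The subproblem is divided into a few \emph{cells}, and the solution is augmented until the waiting terminals in each cell are connected to one another. One record per cell is then enough.

We do the same for the relation ``joined by $j$ edge-disjoint paths.'' The difficulty is paying for the augmentation. Connected components are disjoint, so each can pay from its own length. The classes of $j$-connectivity share edges, and the paths of one class may run through many others. We prove that the Steiner trees of all the classes nevertheless have total length at most $j$ times that of the network (Lemma~\ref{lem:sum}). We also show that few classes cross a small separator.

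Without coordinates, we describe cells by ordered lists of balls, following~\cite{BHM}. The potential that pays for merging is in the spirit of the widths used by Gupta and Kumar~\cite{GK}. For large requirements we use a second idea from~\cite{BH}: numbers are stored with bounded relative precision. This gives a bicriteria solution, which we then repair.

\section{Preliminaries}\label{sec:prelim}

Let $n$ bound the number of vertices, edges and terminals, and assume $0<\eps\le 1/4$. We prove ratios of the form $1+O(\eps)$; rescaling $\eps$ gives the theorems. Components of $G$ can be solved separately, so we take $G$ to be connected. Its shortest-path metric is $\dist$, and $\st(X)$ is the minimum length of a tree containing $X$.

For a network $H$, let $\cut_H(S)$ be the number of edges with exactly one end in $S$. Let $\lambda_H(u,v)$ be the minimum of $\cut_H(S)$ over sets separating $u$ from $v$, with $\lambda_H(v,v)=\infty$. By Menger's theorem this is the number of edge-disjoint paths. Since $\lambda_H(u,v)\ge\min\{\lambda_H(u,x),\lambda_H(x,v)\}$, the relation $\lambda_H\ge j$ is an equivalence. We call its classes the \emph{$j$-classes}. Lowering multiplicities above $k$ to $k$ does not change $\min\{\lambda_H,k\}$.

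\begin{theorem}[Gomory and Hu~\cite{GH}]\label{thm:gh}
Let $P$ be a nonempty set of vertices of a multigraph. There are a tree on $P$ and a partition of all vertices into parts $W_p\ni p$, for $p\in P$, with the following property. For every tree edge $pp'$, the union of the parts on one side of it is a minimum $p$--$p'$ cut.
\end{theorem}

\begin{theorem}[Jain~\cite{Jain}]\label{thm:jain}
Call $x\ge0$ a fractional solution if it puts weight at least $r$ on every cut separating a demand of requirement $r$. In time polynomial in $n$ and $k$, one can find a feasible network whose length is at most twice that of every fractional solution.
\end{theorem}

In Sections~\ref{sec:struct}, \ref{sec:algo} and~\ref{sec:large}, we move each end of each demand to a new vertex, attached by an edge of length zero. Every terminal then has degree one in $G$ and belongs to one demand. Its \emph{level} is the requirement of that demand, and $J$ denotes the set of levels.

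A \emph{decomposition tree} is a rooted binary tree whose leaves are the edges of $G$. For a node $t$, let $E_t$ be the set of edges below it and $V_t$ the set of their ends. The \emph{boundary} $\partial_t$ consists of the vertices of $V_t$ that also meet an edge outside $E_t$. We write $H_t$ for the part of a network $H$ on $E_t$. A terminal is \emph{active} at $t$ if it lies in $V_t$ and its mate does not.

A tree decomposition of width $w$ can be made binary, with width $O(w)$ and depth $O(\log n)$~\cite{BodH}. Assign each edge to a bag containing it, and hang the edges of each bag from it in a balanced way. This gives a decomposition tree of depth $D=O(\log n)$ whose boundaries have size at most $\beta=O(w)$. We fix such a tree. For constant $w$, the initial decomposition can be found in polynomial time~\cite{BodH}.

\section{Structural theorem}\label{sec:struct}

A \emph{ball} is the set of terminals within some distance of some terminal. There are at most $n^2$ balls. A \emph{layout} of size $\gamma$ for a node $t$ gives, for each level $j$, a list of at most $\gamma$ balls covering the active terminals of level $j$. Two active terminals are in the same \emph{cell} if they have the same level and the first listed ball containing each of them is the same.

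Given a layout for every node, a network $H$ is \emph{$\mu$-local} if $\lambda_H(z,z')\ge\mu j$ whenever $z$ and $z'$ share a cell of level $j$.

\begin{theorem}\label{thm:local}
For each of the following two choices, there are layouts of size $\gamma$ and a feasible $\mu$-local network of length at most $(1+\eps)\OPT$:
\begin{enumerate}
\item[(a)] $\mu=1$ and $\gamma=\lceil 4\beta k^3/\eps\rceil$;
\item[(b)] $\mu=1-\eps$ and $\gamma=\lceil 16\beta|J|(1+\ln n)/\eps^2\rceil$.
\end{enumerate}
\end{theorem}

Part (b) is needed only for Theorem~\ref{thm:qptas}. We begin with two lemmas about arbitrary networks. The first says that many classes have a region to themselves.

\begin{lemma}\label{lem:half}
Let $0\le j'<j$, and let $X_1,\dots,X_m$ be nonempty vertex sets. Suppose that $\lambda_H\ge j$ within each set and $\lambda_H\le j'$ between different sets. Then there are disjoint sets $W_i\supseteq X_i$ such that, for at least $m/2$ indices $i$, any two vertices of $X_i$ are joined by at least $j-j'$ edge-disjoint paths in $H[W_i]$.
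\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:gh} to one vertex from each $X_i$. The cut of each tree edge has at most $j'$ edges, so it splits no $X_i$. Hence $X_i$ lies in its own part $W_i$. At least half of the nodes of a tree have degree at most two. For such a node, at most $2j'$ edges leave $W_i$. A path with both ends in $W_i$ that leaves $W_i$ uses at least two of these edges. So at most $j'$ out of $j$ edge-disjoint paths leave.
\end{proof}

The second lemma provides the budget for the augmentation.

\begin{lemma}\label{lem:sum}
If $X_1,\dots,X_m$ are nonempty subsets of distinct $j$-classes of $H$, then
\[ \sum_{i=1}^m \st(X_i)\le j\cdot\len(H). \]
\end{lemma}

\begin{proof}
We allow any pair $uv$ as an edge, with length $\dist(u,v)$, and use induction on $m$. The case $m=0$ is trivial.

Apply Theorem~\ref{thm:gh} to one vertex from each $X_i$. Number the sets so that the chosen vertex $p\in X_m$ is a leaf of the tree, or its only node. Then $\cut_H(W_p)<j$. Let $U$ be an inclusion-minimal subset of $W_p$ with $p\in U$ and $\cut_H(U)<j$. Such a cut cannot split $X_m$, so $X_m\subseteq U$.

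Take a nonempty $S\subseteq U\setminus\{p\}$. Let $a(S)$ count the edges between $S$ and $U\setminus S$, and let $b(S)$ count those between $S$ and the complement of $U$. By minimality,
\[ j\le \cut_H(U\setminus S)=\cut_H(U)-b(S)+a(S), \]
so $a(S)\ge b(S)+1$. In particular $H[U]$ is connected, and therefore $\st(X_m)\le\len(H[U])$. Since $b(S)+1\le j$, we also get
\begin{equation}\label{eq:slack}
b(S)\le (1-1/j)\,(b(S)+1)\le(1-1/j)\,a(S).
\end{equation}

Form $H'$ by deleting the edges inside $U$ and moving to $p$ the inner end of every edge that leaves $U$. Put $S_\rho=\{v\in U:\dist(v,p)>\rho\}$. By~\eqref{eq:slack}, the total distance by which ends are moved is
\[ \int_0^\infty b(S_\rho)\,d\rho\le\Big(1-\frac1j\Big)\int_0^\infty a(S_\rho)\,d\rho\le\Big(1-\frac1j\Big)\len(H[U]). \]
The last step holds because an edge $uv$ inside $U$ contributes $|\dist(u,p)-\dist(v,p)|$ to the integral. It follows that
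\[ \len(H')\le\len(H)-\len(H[U])/j\le\len(H)-\st(X_m)/j. \]

Apart from isolated vertices, $H'$ is $H$ with $U$ contracted. So each of $X_1,\dots,X_{m-1}$ still lies in a $j$-class. These classes are distinct, because the cuts of the tree do not split $U$ and thus keep their sizes. The induction hypothesis for $H'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $H^*$ be an optimal network, and fix a level $j$. The $j$-classes of $H^*$ partition the terminals of level $j$ into \emph{groups}. Mates lie in the same group. We collect groups into \emph{families}. Initially, two groups share a family if $\lambda_{H^*}\ge\mu j$ between them. The \emph{weight} of a family is the largest value of $\st(X)$ among its groups. Let $\Phi_j$ be the initial sum of the weights.

In case (a) every family is a single group, and Lemma~\ref{lem:sum} gives $\Phi_j\le j\,\OPT$.

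In case (b), take a heaviest group from each family, and order these as $X_1,X_2,\dots$ by non-increasing $\st$. Apply Lemma~\ref{lem:half} to the first $i$ of them, with $j'=(1-\eps)j$. For at least $i/2$ of these groups $X$, with regions $W$, giving each edge of $H^*[W]$ the weight $1/(\eps j)$ yields a fractional Steiner tree for $X$. By Theorem~\ref{thm:jain}, $\len(H^*[W])\ge\eps j\st(X)/2$. The regions are disjoint, so $\st(X_i)\le 4\OPT/(i\eps j)$. Summing over $i$ gives $\Phi_j\le 4(1+\ln n)\OPT/(\eps j)$.

We now augment $H^*$. Put $\delta=\eps/k^3$ in case (a), and $\delta=\eps^2/(4|J|(1+\ln n))$ in case (b). Suppose that two families of level $j$, of weights $\omega\le\omega'$, have terminals at distance at most $\delta\omega$. We then add $j$ copies of a shortest path between these terminals and merge the families. We repeat this as long as possible.

Throughout, the terminals of a family have pairwise connectivity at least $\mu j$. A merge costs at most $j\delta\omega$ and lowers the sum of the weights by $\omega$. So the total cost, over all levels, is at most $\sum_{j\in J}j\delta\Phi_j\le\eps\,\OPT$. Let $H$ be the resulting network. Any two groups $X,Y$ of the same level in different final families satisfy
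\begin{equation}\label{eq:far}
\dist(X,Y)>\delta\min\{\st(X),\st(Y)\}.
\end{equation}

It remains to build the layouts. In each group $X$, choose a maximal set of terminals with pairwise distances greater than $\delta\st(X)$. They lie on a closed walk of length $2\st(X)$, so there are at most $2/\delta$ of them. The balls of radius $\delta\st(X)$ around them cover $X$. We call these the balls of $X$.

Fix a node $t$, and consider the groups of level $j$ that contain an active terminal. Every path from an active terminal to its mate meets $\partial_t$. By Lemma~\ref{lem:half}, applied to $H^*$ with $j'=j-1$, at least half of these groups have a vertex of $\partial_t$ in their region. Hence there are at most $2\beta$ such groups. Sort them by non-decreasing $\st$ and list their balls in that order. The list has at most $4\beta/\delta\le\gamma$ entries.

Let $z$ be an active terminal in a group $Y$, and let the first ball containing $z$ be a ball of $X$. Then $X$ comes no later than $Y$, so $\st(X)\le\st(Y)$. Also $\dist(X,Y)\le\delta\st(X)$. By~\eqref{eq:far}, $X$ and $Y$ are in the same family. Thus every cell lies within one family, and $H$ is $\mu$-local.
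\end{proof}

\section{The algorithm}\label{sec:algo}

The algorithm has three parameters: the layout size $\gamma$, a number $\alpha\le1$, and a finite \emph{catalog} of non-negative set functions. For Theorem~\ref{thm:tw} we take $\alpha=1$, and the catalog consists of all functions with values in $\{0,\dots,k\}$.

A \emph{configuration} for a node $t$ consists of:
\begin{itemize}
\item a layout of size $\gamma$;
\item for each cell, a terminal of $V_t$ called its \emph{representative};
\item a catalog function $f_t$ on the subsets of $Y_t$, where $Y_t$ is $\partial_t$ together with the representatives;
\item a catalog function $g_t$ on the subsets of $\partial_t$; and
\item if $t$ is a leaf, a multiplicity in $\{0,\dots,k\}$ for its edge.
\end{itemize}
For an active terminal $z$, let $\pi_t(z)$ be the representative of its cell. For any vertex set $S$, we write $f_t(S)$ for $f_t(S\cap Y_t)$ and $g_t(S)$ for $g_t(S\cap\partial_t)$. These values will be lower bounds on the number of edges of the cut inside and outside $E_t$. Note that $|Y_t|\le p$, where $p=\beta+|J|\gamma$.

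\subsection{The dynamic programming}

Choose a configuration for every node, and let $H$ be the network given by the multiplicities. Let $t$ be an internal node with children $a$ and $b$. Its \emph{test pairs} of level $j$ are:
\begin{itemize}
\item $(\pi_a(s),\pi_b(s'))$, for mates $s\in V_a$ and $s'\in V_b$ of level $j$; and
\item $(\pi_c(z),\pi_t(z))$, for $c\in\{a,b\}$ and each $z\in V_c$ of level $j$ that is active at $t$.
\end{itemize}
The choice is \emph{consistent} if the following hold for all vertex sets $S$.
\begin{enumerate}
\item[(C1)] At the root, $g_t=0$. At a leaf, $f_t(S)\le\cut_{H_t}(S)$, and $\pi_t(z)=z$ if $z$ is active.
\item[(C2)] At an internal node, every representative of $t$ is a representative of $a$ or of $b$.
\item[(C3)] At an internal node,
\[ f_t(S)\le f_a(S)+f_b(S),\qquad g_a(S)\le g_t(S)+f_b(S),\qquad g_b(S)\le g_t(S)+f_a(S). \]
\item[(C4)] If $S$ separates a test pair of $t$ of level $j$, then $f_a(S)+f_b(S)+g_t(S)\ge\alpha j$.
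\end{enumerate}
By (C2) we have $Y_t\subseteq Y_a\cup Y_b$. So (C3) and (C4) need to be checked for at most $2^{2p}$ sets.

Each condition involves only a node and its children, so a consistent choice of minimum length can be found bottom-up. The table entry $T_t[\chi]$ of a leaf is the length of the copies bought by $\chi$, or $\infty$ if (C1) fails. For an internal node, it is the minimum of $T_a[\chi_a]+T_b[\chi_b]$ over all $\chi_a,\chi_b$ that satisfy (C2)--(C4) together with $\chi$. We return the best root entry with $g_t=0$.

If the catalog has at most $C$ functions on any ground set of size at most $p$, the running time is
\begin{equation}\label{eq:time}
(n^{p}\,C\,k)^{O(1)}.
\end{equation}

\subsection{Proof of correctness}

\begin{lemma}\label{lem:sound}
The network $H$ of a consistent choice has $\lambda_H(s,s')\ge\alpha r$ for every demand $(s,s',r)$.
\end{lemma}

\begin{proof}
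Induction from the leaves gives $f_t\le\cut_{H_t}$. Induction from the root then gives $g_t\le\cut_{H\setminus H_t}$. By (C4), every test pair of level $j$ has connectivity at least $\alpha j$ in $H$.

Let $t$ be the lowest node with $s,s'\in V_t$, and let its children be $a$ and $b$, with $s\in V_a$. Follow the representatives of $s$ from its leaf up to $a$, and then those of $s'$ from $b$ down to its leaf. This sequence starts at $s$ and ends at $s'$, and consecutive members form test pairs of level $r$. The claim follows by transitivity.
\end{proof}

\begin{lemma}\label{lem:reps}
Let $H$ be feasible and $\mu$-local, with $\mu\le1$. Representatives can be chosen as in (C1) and (C2) so that every test pair of level $j$ has connectivity at least $\mu j$ in $H$.
\end{lemma}

\begin{proof}
We proceed bottom-up. For a cell of an internal node $t$, pick any terminal $z$ in it, and use the representative that $z$ has in the child containing it. By induction and locality, $\lambda_H(z',\pi_t(z'))\ge\mu j$ for every active terminal $z'$ of level $j$. Feasibility and transitivity now give the claim for both kinds of test pairs.
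\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Take $H$ and the layouts from Theorem~\ref{thm:local}(a), with multiplicities lowered to at most $k$. Take the representatives from Lemma~\ref{lem:reps}. Define
\begin{align*}
f_t(A)&=\min\big\{k,\ \min\{\cut_{H_t}(S):S\cap Y_t=A\}\big\},\\
g_t(A)&=\min\big\{k,\ \min\{\cut_{H\setminus H_t}(S):S\cap \partial_t=A\}\big\}.
\end{align*}
Conditions (C1) and (C2) are immediate.

For the other two, fix an internal node $t$ and a set $S$. Choose sets attaining the inner minima in $f_a(S)$, $f_b(S)$ and $g_t(S)$. A vertex that meets two of the edge sets $E_a$, $E_b$ and $E(G)\setminus E_t$ lies on both of the corresponding boundaries, where the chosen sets agree with $S$. So the three sets can be glued into one set $S'$. It attains all three inner minima and agrees with $S$ on $Y_a\cup Y_b$.

Using $S'$ in the definitions of $f_t$, $g_a$ and $g_b$ proves (C3). If $S$ separates a test pair of level $j$, then so does $S'$. Thus $f_a(S)+f_b(S)+g_t(S)\ge\min\{k,\cut_H(S')\}\ge j$, which is (C4).

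The algorithm therefore returns a network of length at most $(1+\eps)\OPT$, which is feasible by Lemma~\ref{lem:sound}. Both $p=O(wk^4/\eps)$ and $C=(k+1)^{2^p}$ are constants, so~\eqref{eq:time} is polynomial.
\end{proof}

\subsection{Highlights of the new ideas}

In~\cite{BH}, the terminals of a cell are connected \emph{inside} the subproblem. That is the wrong condition for higher connectivity. A cycle through all terminals satisfies every demand of requirement two, but a subproblem sees only paths of it. Our locality property therefore refers to the whole network.

This has two consequences. First, the algorithm must verify locality using edges it has not yet chosen. That is the purpose of $g_t$ and of the second kind of test pair. (Inside and outside tables were used for rooted requirements by Chalermsook et al.~\cite{CDELV}.) Second, a class no longer owns edges to which its merges can be charged, and Lemma~\ref{lem:sum} replaces that ownership.

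\section{Planar graphs and Euclidean spaces}\label{sec:reduce}

We follow the framework of Klein~\cite{KleinTSP}: find a light graph that contains a near-optimal solution, and then contract a cheap part of it to get bounded treewidth. We first show that a survivable network can be viewed as a union of Steiner trees. This makes the light graph available for every $k$. In the planar case we contract edges of length zero in advance.

\subsection{Networks as unions of trees}

For a hypergraph $K$, let $\cut_K(S)$ count the hyperedges \emph{split} by $S$, that is, those with vertices on both sides. Define $\lambda_K$ as before.

In a graph with designated terminals, the \emph{element connectivity} of two terminals is the maximum number of paths between them that share no edge and no non-terminal. Extending a result of Hind and Oellermann, Chekuri and Korula proved the following.

\begin{theorem}[\cite{CK}]\label{thm:ck}
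For any edge between two non-terminals, either deleting it or contracting it preserves the element connectivity of all pairs of terminals.
\end{theorem}

\begin{lemma}\label{lem:elim}
Let $K$ be a hypergraph and $Q$ a set of vertices. Call two hyperedges adjacent if they share a vertex of $Q$. The hyperedges can be partitioned into \emph{bundles}, each connected under this adjacency, with the following property. Let $K'$ have one hyperedge for each bundle, namely the union of its members minus $Q$. Then $\lambda_{K'}(u,v)=\lambda_K(u,v)$ for all $u,v\notin Q$.
\end{lemma}

\begin{proof}
Build a graph whose terminals are the vertices outside $Q$ and whose non-terminals are the hyperedges. Join each hyperedge to its vertices outside $Q$ and to the adjacent hyperedges. By Menger's theorem, element connectivity in this graph equals $\lambda_K$. Apply Theorem~\ref{thm:ck} until no edge joins two non-terminals, and let the bundles be the sets that were contracted together. Up to parallel edges, which do not affect element connectivity here, the final graph is the incidence graph of $K'$.
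\end{proof}

We say that $K'$ arises by \emph{eliminating} $Q$. Hyperedges disjoint from $Q$ are unchanged. Because a bundle is connected, any set that splits its new hyperedge also splits one of its members.

Apply the lemma to a feasible network, eliminating all non-terminals. The bundles are edge-disjoint connected subgraphs. If we replace each bundle by \emph{any} tree containing its terminals, and add up the multiplicities, the network stays feasible. Indeed, a cut that splits a hyperedge contains an edge of its tree. In particular, the Euclidean optimum is attained by a union of Steiner minimal trees.

\subsection{A light graph}

The term \emph{banyan} for the following object is due to Rao and Smith~\cite{RS}.

\begin{lemma}\label{lem:banyan}
Let $T$ be a tree in a planar graph, or a tree of segments in $\mathbb R^d$. For fixed $\eps$ and $d$, one can find in polynomial time a subgraph (respectively, a geometric graph) of length $O_{\eps,d}(\len(T))$ that contains, for every $X\subseteq V(T)$, a tree through $X$ of length at most $(1+\eps)\st(X)$.
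\end{lemma}

The Euclidean case is the banyan theorem of~\cite{RS}. We prove the planar case in Appendix~\ref{app:banyan}. It is important that there is no additive error, since we replace many small trees.

The terminals need not lie on one cheap tree. To handle this we use prize-collecting clustering.

\begin{theorem}[\cite{BHM}]\label{thm:pc}
Given a graph with edge lengths and vertex potentials $\phi_v\ge0$, one can find in polynomial time a subgraph $Z$ with $\len(Z)\le2\sum_v\phi_v$ and the following property. For every subgraph $F^*$ there is a vertex set $R$ with $\sum_{v\in R}\phi_v\le\len(F^*)$, such that any two vertices outside $R$ that are connected in $F^*$ are connected in $Z$.
\end{theorem}

\begin{lemma}\label{lem:light}
For a planar or Euclidean instance, one can find in polynomial time a subgraph (respectively, a geometric graph) $G'$ of length $O_{\eps,d}(k\,\OPT)$ that supports a feasible network of length at most $(1+3\eps)\OPT$.
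\end{lemma}

\begin{proof}
In the Euclidean case, let $G$ be the complete graph on the terminals. Let $H^*$ be an optimal network. In both cases, $G$ has a forest $F^*$ of length at most $2\OPT$ that connects any two terminals connected in $H^*$. So Theorem~\ref{thm:jain} gives a forest $F$ of length at most $4\OPT$ that connects all pairs of mates.

Contract each component $A$ of $F$ to a vertex of potential $k\len(A)/\eps$, and give the other vertices potential zero. Theorem~\ref{thm:pc} returns $Z$ with $\len(Z)\le 8k\OPT/\eps$. Let $G'$ consist of $F$ and a banyan for a spanning tree of each component of $F\cup Z$. Its length is as claimed.

Take the set $R$ for the image of $F^*$. Buy $k$ copies of each component of $F$ in $R$. This costs at most $2\eps\OPT$ and satisfies the demands in those components.

Let $P$ be the set of remaining terminals. Eliminate from $H^*$ all vertices outside $P$. The vertices of $P$ in one bundle are connected in $H^*$, so they lie in one component of $F\cup Z$. Replace each bundle by a tree in the banyan of that component. These trees satisfy the remaining demands and have total length at most $(1+\eps)\OPT$.
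\end{proof}

\subsection{Reducing the treewidth}

\begin{lemma}\label{lem:contract}
Fix $\delta\in(0,1)$. In a planar graph $G'$, one can find in polynomial time an edge set $Z$ of length at most $\delta\len(G')$ whose contraction leaves treewidth $O(1/\delta)$. The same holds for a geometric graph in $\mathbb R^d$, with treewidth $O_d(\delta^{1-d})$, if we may first subdivide edges and $Z$ may contain new segments between vertices.
\end{lemma}

The planar case is known~\cite{KleinTSP,DHM}. The Euclidean case is a form of the patching of Arora~\cite{Arora} and Rao and Smith~\cite{RS}; we include a proof in Appendix~\ref{app:contract}.

\begin{proof}[Proof of Theorems~\ref{thm:planar} and~\ref{thm:euclid}]
Compute $G'$ by Lemma~\ref{lem:light}. Apply Lemma~\ref{lem:contract} with a constant $\delta$ small enough that $k\len(Z)\le\eps\OPT$. Contract $Z$, and drop the demands whose ends now coincide. The new instance has constant treewidth and optimum at most $(1+3\eps)\OPT$. Solve it by Theorem~\ref{thm:tw}, and add $k$ copies of $Z$.

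A cut that contains an edge of $Z$ has at least $k$ edges, and every other cut is a cut of the contracted instance. So the network is feasible, and its length is $(1+O(\eps))\OPT$.

For the second statement of Theorem~\ref{thm:euclid}, give each end of each edge copy its own new vertex, very close to the old vertex $v$. Join the new vertices at $v$ to each other and to $v$. The graph is now simple, and edge-disjoint paths become internally vertex-disjoint. The added length can be made arbitrarily small. Since vertex-disjoint paths in a simple graph are edge-disjoint, $\OPT$ is also a lower bound for this version.
\end{proof}

\section{Large requirements}\label{sec:large}

When $k$ is large, we can no longer afford $k$ copies of $Z$. We work with polylogarithmic treewidth instead. The catalog of Section~\ref{sec:algo} is then too large, since its size is doubly exponential in $p$. We replace it by cut functions of small weighted hypergraphs.

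\begin{theorem}\label{thm:largetw}
Given a tree decomposition of width $w$, SNDP can be approximated within $1+\eps$ in time $2^{(w\log(nk)/\eps)^{O(1)}}$.
\end{theorem}

Theorem~\ref{thm:qptas} follows by a standard portal construction; see Appendix~\ref{app:qptas}. We use the following result of Kogan and Krauthgamer~\cite{KK}. Every hypergraph on $p$ vertices has a weighted subhypergraph with $O(p^2/\eta^2)$ hyperedges that preserves all cuts within a factor $1\pm\eta$.

\begin{proof}
Round each requirement down to a number of the form $\lceil(1+\eps)^i\rceil$. It keeps at least a $1-\eps$ fraction of its value, and now $|J|=O(\eps^{-1}\log 2k)$. Take $H$ from Theorem~\ref{thm:local}(b), with multiplicities at most $k$, and representatives from Lemma~\ref{lem:reps}. Then $p=(w\log(nk)/\eps)^{O(1)}$. We construct a consistent choice for $H$ with $\alpha=(1-\eps)^2$.

\emph{Exact summaries.} Working from the root down, we define a hypergraph $O_t$ on $\partial_t$ such that $O_t+H_t$ has the same connectivities as $H$ between vertices of $V_t$. At the root, $O_t$ is empty.

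Let $t$ have children $a$ and $b$. To \emph{compress} a child, visit the nodes $u$ of its subtree bottom-up, and at each eliminate the remaining vertices of $V_u\setminus Y_u$. These vertices are not in $\partial_u$, so only hyperedges that came from $H_u$ are affected. Those hyperedges then form a hypergraph $I_u$ on $Y_u$, which we call a \emph{summary} of $u$. By (C2), no vertex of $Y_u$ was eliminated earlier. If $u$ is a leaf, then $\cut_{I_u}\le\cut_{H_u}$. If $u$ has children $u'$ and $u''$, then
\begin{equation}\label{eq:in}
\cut_{I_u}\le\cut_{I_{u'}}+\cut_{I_{u''}}.
\end{equation}

We make three separate runs, each starting from $O_t+H_a+H_b$. In the first, we compress $b$ and then eliminate all vertices outside $V_a$. The part $H_a$ is untouched, and the other hyperedges form $O_a$. It lives on $\partial_a$, has the required property by Lemma~\ref{lem:elim}, and satisfies
\begin{equation}\label{eq:out}
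\cut_{O_a}\le\cut_{O_t}+\cut_{I_b}.
\end{equation}
The second run defines $O_b$ symmetrically. In the third, we compress both children. This preserves connectivities on $Y_a\cup Y_b$. Hence, for the summaries of this run and any $S$ separating a test pair of $t$ of level $j$,
\begin{equation}\label{eq:test}
\cut_{O_t}(S)+\cut_{I_a}(S)+\cut_{I_b}(S)\ge(1-\eps)j.
\end{equation}
Each node receives two summaries for each proper ancestor, so at most $2D$ in all.

\emph{Rounding.} Put $\eta=\eps/(2D+1)$ and $\theta=1-\eta$. Each hypergraph $K$ among the $O_t$ and $I_u$ has at most $p$ vertices and at most $kn$ hyperedges. Sparsify and scale it to get at most $N=O(p^2/\eta^2)$ hyperedges, with cut values between $(1-\eta/4)\cut_K$ and $\cut_K$. Discard hyperedges with fewer than two vertices or with weight below $\eta/(4N)$. Round the other weights down to integer powers of $1-\eta/4$.

Nonzero values of $\cut_K$ are at least one. So the resulting cut function $\sigma_K$ satisfies
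\[ \theta\cut_K\le\sigma_K\le\cut_K. \]
Its weights lie in $[\eta/(8N),kn]$. Call the cut function of any hypergraph with at most $N$ hyperedges and such weights a \emph{sketch}.

The catalog consists of the functions $\theta^i\sigma$, where $0\le i\le2D$ and $\sigma$ is the pointwise maximum of at most $2D$ sketches. It has size $2^{(w\log(nk)/\eps)^{O(1)}}$, so~\eqref{eq:time} gives the claimed running time.

\emph{Consistency.} Set $f_t=0$ at the root, and otherwise define
\[ f_t=\theta^{\,\mathrm{height}(t)}\max_{I_t}\sigma_{I_t}, \]
where the maximum is over the summaries of $t$. For every node, let $g_t=\theta^{\,D+\mathrm{depth}(t)}\sigma_{O_t}$. Condition (C1) is clear.

Replacing the right-hand sides of~\eqref{eq:in} and~\eqref{eq:out} by sketches loses at most one factor of $\theta$. In each inequality of (C3), the exponent of $\theta$ on the left exceeds both exponents on the right by at least one. So (C3) holds. Condition (C4) follows from~\eqref{eq:test} and $\theta^{2D+1}\ge1-\eps$.

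\emph{Repair.} The algorithm thus finds a network of length at most $(1+\eps)\OPT$. By Lemma~\ref{lem:sound}, a demand with original requirement $r$ gets connectivity at least $(1-\eps)^3r\ge r-3\eps r$. Connectivity is an integer, so it is at least $r-\lfloor3\eps r\rfloor$.

An optimal network scaled by $3\eps$ is a fractional solution for the requirements $\lfloor 3\eps r\rfloor$. Theorem~\ref{thm:jain} therefore gives a network for them of length at most $6\eps\OPT$. Cut sizes add, so the sum of the two networks is feasible.
\end{proof}

\section{Conclusion}

We showed that locality survives the passage from Steiner forest to higher connectivity, provided that it is stated for the whole network. This gives planar and Euclidean PTASs for SNDP under any fixed bound on the requirements.

The main remaining question is whether there is a PTAS when $k$ is part of the input. By Theorem~\ref{thm:qptas}, the Euclidean problem with polynomially bounded requirements is not APX-hard unless NP has quasi-polynomial-time algorithms. It would also be good to have an exponent independent of $k$ and $\eps$. Finally, our results for graphs rely on repeated edges, and we leave open the version in which each edge can be bought only once.

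\appendix
\section{Deferred proofs}

\subsection{Planar banyans}\label{app:banyan}

\emph{Cutting open} a plane graph along a tree $T$ doubles the edges of $T$ and creates a face bounded by a simple cycle of length $2\len(T)$. A subgraph of the cut-open graph maps back to the original graph with no increase in length. We use three known results.

\begin{enumerate}
\item[(F1)] \emph{Strips} (Klein~\cite{KleinSubset}; see also~\cite{BKMtree}). The cut-open graph can be divided in polynomial time into regions called strips. Each strip is bounded by two paths $N$ and $S$ with common ends. Within the strip, $N$ is a shortest path, and every proper subpath of $S$ is at most $1+\eps$ times as long as the distance between its ends. The boundaries cover the doubled tree and have total length $O(\len(T)/\eps)$.

\item[(F2)] \emph{Small components} (Borchers and Du~\cite{BD}). Let $q=2^{\lceil1/\eps\rceil}$. For any vertex set $X$ in a connected graph, there is a connected hypergraph on $X$ whose hyperedges $X'$ have size at most $q$ and satisfy $\sum_{X'}\st(X')\le(1+\eps)\st(X)$.

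\item[(F3)] \emph{Additive error} (Pilipczuk et al.~\cite{PPSL}). Suppose a face of a plane graph is bounded by a simple cycle of length $W$. One can find in polynomial time a subgraph of length $\zeta^{-O(1)}W$ that contains, for every set of pairs on this cycle, a Steiner forest within an additive $\zeta W$ of the optimum.
\end{enumerate}

We use (F3) after cutting open along a tree $T'$. A Steiner tree for $X\subseteq V(T')$ becomes a forest there. Any subgraph that connects the same pairs of cycle vertices maps back to one that connects $X$. So we get a subgraph of length $\zeta^{-O(1)}\len(T')$ that preserves $\st(X)$ up to an additive $2\zeta\len(T')$, for all $X\subseteq V(T')$.

\begin{proof}[Proof of Lemma~\ref{lem:banyan} for planar graphs]
Apply (F1), and put all strip boundaries in the banyan. Split an optimal tree for a subset of $V(T)$ at the boundary vertices it visits. Each piece is a boundary edge or a tree inside one strip. It is therefore enough to preserve, within each strip, the Steiner trees of sets $X$ of boundary vertices. By (F2) we may assume $|X|\le q$.

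Fix a strip, and measure $\dist$ and $\st$ inside it. Let $h(x)=\dist(x,N)$. We choose columns as in~\cite{KleinSubset}. Let $s_0$ be the first vertex of $S$, and let $s_{i+1}$ be the first vertex $x$ after $s_i$ with $\len(S[s_i,x])>\eps h(x)$. Then $\sum_ih(s_i)\le\len(S)/\eps$. Add a shortest path from each $s_i$ to $N$, called its \emph{column}.

Every vertex $x$ of $S$ has an \emph{anchor} $s_i$ with $\len(S[s_i,x])\le\eps h(x)$, and hence $|h(s_i)-h(x)|\le\eps h(x)$. Through its anchor, $x$ reaches $N$ by a path of length at most $2h(x)$.

For each $i$ with $h(s_i)>0$, let $P_i$ be the set of boundary vertices within distance $L_i=3q\,h(s_i)/\eps$ of $s_i$. These lie on a tree of length $O(L_i)$, taken from a subpath of $N$, a proper subpath of $S$, and the column. Apply (F3) to this tree, with $\zeta$ a small multiple of $\eps^2/q$. We add the resulting subgraph. It has length $O_\eps(h(s_i))$ and preserves $\st(X)$ up to an additive $\eps h(s_i)$ for all $X\subseteq P_i$. The total length added over all strips is $O_\eps(\len(T))$.

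Now let $|X|\le q$ and $\ell=\st(X)$. If $X$ avoids $N$, the subpath of $S$ between its extreme vertices is proper and has length at most $(1+\eps)\ell$. Otherwise $h(x)\le\ell$ for all $x\in X$, and there are two cases.

Suppose that $h(x)\le\eps\ell/q$ for all $x\in X$. Join each vertex of $X\setminus N$ to $N$ through its anchor, at total cost at most $2\eps\ell$. The vertices reached, together with $X\cap N$, have pairwise distances at most $(1+4\eps)\ell$. Since $N$ is a shortest path, a subpath of at most this length contains them all. The total is at most $(1+6\eps)\ell$.

Otherwise, some $x\in X$ has $h(x)>\eps\ell/q$. Its anchor $s_i$ satisfies $\eps\ell/(2q)<h(s_i)\le2\ell$. Every vertex of $X$ is within $\ell+\eps h(x)\le3\ell/2<L_i$ of $s_i$. So $X\subseteq P_i$, and the subgraph added for $P_i$ contains a tree through $X$ of length at most $(1+2\eps)\ell$.

Rescaling $\eps$ finishes the proof.
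\end{proof}

\subsection{Contraction in Euclidean space}\label{app:contract}

\begin{proof}[Proof of Lemma~\ref{lem:contract} for geometric graphs]
We treat each component separately. Let $G'$ be connected, with at most $n$ vertices and edges, and scale it to have length $\Lambda=2\sqrt d\,n/\delta$. Place a unit grid so that no vertex lies on a grid hyperplane and no point of an edge lies on two. Subdivide the edges at all crossings with grid hyperplanes, identifying crossings that coincide. There are at most $\sqrt d\,\Lambda+dn\le2\sqrt d\,\Lambda$ crossings. In each unit cube, connect the original vertices by segments of $Z$. This costs at most $n\sqrt d=\delta\Lambda/2$.

Let $L$ be the smallest power of two above $\Lambda$, and shift the dyadic cubes by a uniformly random vector in $\{0,\dots,L-1\}^d$. For a grid hyperplane $h$, let $s(h)\le L$ be the largest side of a dyadic cube with a facet on $h$. Then $\Pr[s(h)\ge y]\le1/y$ for all $y>0$. The dyadic subdivision of $h$ itself, continued below unit size, depends only on the other coordinates of the shift. It is therefore independent of $s(h)$.

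Let $m$ be the smallest power of two with $m\ge8d/\delta$. Call the dyadic cubes of $h$ with side $s(h)/m$ its \emph{tiles}. Fix an order on the crossings of $h$. For a crossing $x$, let $\tau(x)$ be the side of the smallest dyadic cube of $h$ that contains $x$ and an earlier crossing, if there is one. If $\tau(x)\le s(h)/m$, add to $Z$ the segment from $x$ to that earlier crossing. These segments connect exactly the crossings that share a tile.

Given the other coordinates of the shift, the expected cost for $x$ is at most $\sqrt d\,\tau(x)/(m\tau(x))=\sqrt d/m$. The expected total is at most $2d\Lambda/m\le\delta\Lambda/2$. There are polynomially many shifts, and we take the best.

Contract $Z$. For a dyadic cube $R$ of side $s\ge1$, call a vertex \emph{exposed} if it meets edges both inside and outside $R$. An exposed vertex comes from a tile. If a hyperplane $h$ passes through the interior of $R$, then $s(h)<s$. Each of its tiles then lies inside $R$ or outside it, and is not exposed. If $h$ contains a facet of $R$, then $s(h)\ge s$, and at most $m^{d-1}$ tiles overlap that facet. So at most $2dm^{d-1}$ vertices are exposed.

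Give each cube of side greater than one a bag containing the exposed vertices of its children. Give each unit cube a bag containing its exposed vertices and its inner vertex, if it has one. Add a root above the at most $2^d$ cubes of side $L$ that meet $G'$, treating them as its children. This is a tree decomposition of width $O_d(m^{d-1})$.
\end{proof}

\subsection{Euclidean instances with large requirements}\label{app:qptas}

The following reduction uses the portals of Arora~\cite{Arora} in the manner of Talwar~\cite{Talwar}.

\begin{proof}[Proof of Theorem~\ref{thm:qptas}]
Let $n$ bound the numbers of terminals and demands, and let $\Delta$ be the largest distance between mates. Then $\Delta\le\OPT\le nk\Delta$. By Lemma~\ref{lem:elim}, some optimal network is a union of Steiner minimal trees, each with at most $2n$ edges. The paths of one demand need at most $kn$ of these trees. So we may assume that the network has at most $2n^3k$ edges.

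Link terminals that are within distance $nk\Delta$. The resulting components can be solved separately, and each has diameter at most $n^2k\Delta$. Move all vertices to a grid of spacing $\eps\Delta/(n^3k)$, and join each terminal to its grid point by $k$ edges. This costs $O_d(\eps\Delta)$. After scaling, each instance lies in an integer grid of side $L=(nk/\eps)^{O(1)}$.

Take a randomly shifted dyadic dissection, and let $m=\Theta(\eps^{-1}\log L)$ be a power of two. The \emph{portals} of a half-open cube of side $s$ are its grid points congruent to its corner modulo $\max\{1,s/m\}$. For each cube, join all portals of its children pairwise by segments. A portal of a cube is also a portal of the child containing it. So these cliques are the bags of a tree decomposition of width at most $(2m)^d$.

An edge $uv$ can be rerouted by climbing from each end, through nearby portals, to the smallest cube containing both. If that cube has side $s$, the detour is $O_d(s/m)$. The ends lie in different cubes of side $s/2$ with probability $O_d(|uv|/s)$. Summing over the $O(\log L)$ values of $s$, the expected detour is $O_d(\eps|uv|)$.

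For some shift, this graph therefore supports a feasible network of length $(1+O_d(\eps))\OPT$. Every network in it is a Euclidean network of the same length. We try all shifts and apply Theorem~\ref{thm:largetw}.
\end{proof}

\end{document}
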